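\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{{\rm E}}
\newcommand{\bd}{{\bf B}^{\bf 2}}
\newcommand{\1}{{\bf 1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\cac}{\mathcal C}
\newcommand{\cg}{\mathcal G}
\newcommand{\ck}{\mathcal K}
\newcommand{\cq}{\mathcal Q}
\newcommand{\cj}{\mathcal J}
\newcommand{\fs}{\mathfrak s}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Stationary solutions of delay equations driven by fractional rough paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the stationary solutions of dissipative delay equations driven by a fractional Brownian motion with Hurst parameter $H>\frac13$. The diffusion coefficient may be degenerate and may depend on the past. Under a bracket condition, there are finitely many ergodic stationary solutions, exactly one on each minimal invariant set of the associated control system. Their number and their supports therefore do not depend on $H$. Every solution can be coupled to one of them by time $t$, up to a probability of order $\exp(-ct^{2\min(H,1-H)})$. This exponent is optimal for $H<\frac12$.
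\end{abstract}

\maketitle

\section{Introduction}

Rough paths theory \cite{Ly,Gu,CQ} gives a meaning to differential equations driven by a fractional Brownian motion (fBm), and much work has since gone into their behaviour for large times. The solutions are not Markov processes, so the classical methods do not apply. For equations without delay, uniqueness of the stationary solution was proved by Hairer \cite{Ha} for additive noise, by Hairer and Ohashi \cite{HO} for elliptic noise, and by Hairer and Pillai \cite{HP} under H\"ormander's condition and a controllability assumption. In the elliptic case with $H>\frac13$, the law converges at least at the rate $t^{-1/8+\ep}$, see \cite{Ha,FP,DPT}. Faster rates are obtained in \cite{PR,LS} for additive noise and drifts which are contracting or nearly so.

In this article we treat equations with delay,
\begin{equation}\label{eq:main}
dX_t=V_0(\fs X_t)\,dt+\si(\fs X_t)\,dB_t,\qquad
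\fs X_t=(X_t,X_{t-r_1},\ldots,X_{t-r_k}).
\end{equation}
Here $X$ takes values in $\R^n$, the delays $0=r_0<r_1<\dots<r_k=r$ are arbitrary, the matrix $\si$ has columns $V_1,\ldots,V_d$, and $B$ is a $d$-dimensional fBm with $H\in(\frac13,1)$. The integral is the one constructed by Neuenkirch, Nourdin and Tindel \cite{NNT} from the delayed L\'evy area.

We compare (\ref{eq:main}) with the deterministic control system
\begin{equation}\label{eq:control}
\dot x_t=V_0(\fs x_t)+\si(\fs x_t)u_t,\qquad u\in L^1_{\rm loc}.
\end{equation}
Let $\cac=C([-r,0];\R^n)$, and write $\vp_t(\xi,u)\in\cac$ for the segment $(x_{t+s})_{-r\le s\le0}$ of the solution with initial path $\xi\in\cac$. A non-empty closed set $F\subset\cac$ is \emph{invariant} if $\vp_t(F,u)\subset F$ for all $t$ and $u$. It is \emph{minimal} if it contains no smaller invariant set.

\begin{hypothesis}\label{hyp:diss}
The functions $V_0,\ldots,V_d$ are smooth, their derivatives of every order $\ge1$ are bounded, and $\si$ is bounded. There are $C_0,c_0>0$ such that
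$\|\vp_t(\xi,0)\|_\infty\le C_0(e^{-c_0t}\|\xi\|_\infty+1)$ for all $t$ and $\xi$.
\end{hypothesis}

This holds, for instance, if $V_0$ is a bounded smooth perturbation of a stable linear drift. The unforced equation may be chaotic.

To state the bracket condition, let $G\subset\R$ be the group generated by the delays. Consider configurations ${\bf x}=(x_\rho)_{\rho\in G}$, where $x_\rho\in\R^n$ stands for $X_{t+\rho}$, and the vector fields
$$
V_i^\rho({\bf x})=V_i(x_\rho,x_{\rho-r_1},\ldots,x_{\rho-r_k})\cdot\frac{\partial}{\partial x_\rho},
\qquad {\bf V}_0=\sum_{\rho\in G}V_0^\rho .
$$
Let $\mathcal W$ be the smallest set which contains the $V_i^\rho$ with $i\ge1$, and is stable under brackets with these fields and with ${\bf V}_0$. Each element of $\mathcal W$ has finitely many non-zero components and depends on finitely many variables.

\begin{hypothesis}\label{hyp:bra}
There is a finite subset of $\mathcal W$ whose linear span contains, at every ${\bf x}$, the $n$ directions $\partial/\partial x_0$.
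\end{hypothesis}

This condition holds if $\si$ has rank $n$ everywhere. It also allows the noise to reach some coordinates only through the delayed terms, see Section \ref{sec:ex}.

A \emph{stationary solution} is a pair $(X,B)$ indexed by $\R$ with three properties: $B$ is a fBm and (\ref{eq:main}) holds on every interval; the law of $(X_{t+\cdot},B_{t+\cdot}-B_t)$ does not depend on $t$; and $(X_s)_{s\le0}$ is conditionally independent of $B$ given $(B_s)_{s\le0}$. As in \cite{Ha}, the last property excludes solutions which anticipate the noise. We identify stationary solutions with the same law. The \emph{support} of a stationary solution is the support in $\cac$ of the law of its segment. We will prove the following.

\begin{theorem}\label{thm:main}
Assume Hypotheses \ref{hyp:diss} and \ref{hyp:bra}. Let $\frac13<H<1$ and $\theta=2\min(H,1-H)$.
\begin{enumerate}
\item The system (\ref{eq:control}) has finitely many minimal sets $F_1,\ldots,F_q$, and $q\ge1$.
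\item Each $F_i$ is the support of exactly one stationary solution $X^{[i]}$ of (\ref{eq:main}). These solutions are ergodic, and every stationary solution is a mixture of them.
\item There are $C,c>0$ with the following property. For $\xi\in C^1([-r,0];\R^n)$ and $t\ge0$, the solution $X$ starting from $\xi$ can be coupled with $X^{[1]},\ldots,X^{[q]}$ so that
$$
P\big(\exists i:\ |X_s-X^{[i]}_s|\le Ce^{-cs}\ \text{ for all } s\ge t\big)\ \ge\ 1-C(1+\|\xi\|_{C^1})\,e^{-ct^{\theta}} .
$$
\item For $H<\frac12$, the exponent $\theta$ cannot be increased in general, even when $q=1$.
\end{enumerate}
\end{theorem}

In particular, the stationary solution is unique for one value of $H$ if and only if it is unique for all of them. This happens exactly when some path of $\cac$ can be approached by (\ref{eq:control}) from every initial path, which is always the case for elliptic $\si$. We do not claim that $\theta$ is optimal for $H>\frac12$.

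For Brownian motion and without delay, the link between invariant measures and invariant control sets goes back to Kliemann \cite{Kl} and Arnold and Kliemann \cite{AK}. A delay in the diffusion coefficient can destroy the strong Feller property on which that theory rests. Hairer, Mattingly and Scheutzow \cite{HMS} showed that the initial path may then be recovered from the solution at any later time, and they proved unique ergodicity for elliptic Brownian equations by asymptotic coupling. For fractional delay equations, Ghani Varzaneh and Riedel \cite{GR} obtained a Lyapunov spectrum, invariant manifolds and local stability, and linear equations are treated in \cite{GJR}. We know of no earlier result on uniqueness of the stationary solution for $H\ne\frac12$ without a stability assumption, even for elliptic $\si$. Brackets involving the delays appear in control theory \cite{CM}, and in the work of Chhaibi and Ekren \cite{CE} on densities.

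The proof has three ingredients. The first is pathwise. We show that a finite-dimensional change of the noise can reduce the distance between two close solutions by any prescribed factor. The idea of combining compactness with approximate controllability of the linearised equation comes from \cite{HM,KNS}; see \cite{KS,GK} for bounded stationary noises. Here the equation has in general no continuous flow on $\cac$, so the duality argument must be carried out in a space of controlled paths. We do this by following short pulses through the delays.

The second ingredient concerns (\ref{eq:control}). The local contraction separates the minimal sets, and it allows us to remove any time lag between two controlled trajectories. This replaces the usual controllability assumption.

The third ingredient is a coupling. We split off from $B$ a sequence of independent finite-dimensional Gaussian vectors, and we modify only these. A failed attempt then leaves no memory in the noise.

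The article is organised as follows. Section 2 recalls the integral of \cite{NNT}. Section 3 contains the estimates on the solution, and Section 4 the local contraction. These three sections are deterministic. In Section 5 we apply them to fBm and study the control system. In Section 6 we construct the coupling and prove Theorem \ref{thm:main}.

\section{Algebraic integration with delay}

Hypotheses \ref{hyp:diss} and \ref{hyp:bra} are in force from now on. We fix $\frac13<\frac1p<\al<\frac12$. For a path $y$ we write $y_{st}=y_t-y_s$. The $p$-variation on $I$ of a function of one or two indices is denoted by $\|\cdot\|_{p;I}$.

\subsection{The driving path}

The basic assumption is that of \cite{NNT}.

\begin{hypothesis}\label{hyp:rp}
The path $B:\R\to\R^d$ is locally $\al$-H\"older. For $v\in\{-r_0,\ldots,-r_k\}$ it has a locally $2\al$-H\"older delayed L\'evy area $\bd(v)$, which satisfies Chen's relation
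$\bd_{st}(v)-\bd_{su}(v)-\bd_{ut}(v)=B_{s+v,u+v}\otimes B_{ut}$.
\end{hypothesis}

We measure the size of $B$ by the continuous superadditive function
$$
w(I)=|I|^p+\sum_{j=0}^k\Big(\|B\|^p_{p;I-r_j}+\|\bd(-r_j)\|^{p/2}_{p/2;I}\Big).
$$
Locally, $w(I)\le C|I|^{\al p}$. We will also need a stronger assumption. Set $B^{(\ep)}_t=\frac1{2\ep}\int_{t-\ep}^{t+\ep}B_s\,ds$, where $\ep$ tends to $0$ along the powers of $\frac12$.

\begin{hypothesis}\label{hyp:typ}
(i) $B^{(\ep)}\to B$ locally in $\al$-H\"older norm. For every $v\in G$, the integrals
$$
\int_s^tB_{s+v,u+v}\otimes dB^{(\ep)}_u,\qquad
\int_s^tB^{(\ep)}_{s+v,u+v}\otimes dB_u,\qquad
\int_s^tB^{(\ep)}_{s+v,u+v}\otimes dB^{(\ep)}_u
$$
converge locally in $2\al$-H\"older norm to the same limit $\bd_{st}(v)$.

(ii) For $t$ in a dense subset of $\R$, no non-trivial finite linear combination of the increments $B^i_{t+\rho,t+\rho+h}$, with $1\le i\le d$ and $\rho\in G$, is $O(h^{2\al})$ as $h\downarrow0$.
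\end{hypothesis}

By (i), any finite family of shifted paths $B_{\cdot+\rho}$, $\rho\in G$, is a geometric rough path. Condition (ii) says that this family is truly rough in the sense of \cite{FS}.

\subsection{Controlled paths}

A \emph{delayed controlled path} on $I$ is a path $z$, together with densities $z'=(z^{(0)},\ldots,z^{(k)})$, such that
$$
z_{st}=\sum_{j=0}^kz^{(j)}_sB_{s-r_j,t-r_j}+\rho^z_{st},\qquad
[z]_I:=\|z\|_{p;I}+\|z'\|_{p;I}+\|\rho^z\|_{p/2;I}<\infty .
$$
It is a \emph{controlled path} if $z^{(j)}=0$ for $j\ge1$. We allow $z$ and $z'$ to jump. The controlled paths form a Banach space $\cq(I)$ for the norm $\|z\|_I=\|z\|_\infty+\|z'\|_\infty+[z]_I$. For $0<\delta\le1$ we also use the equivalent norm
$$
|z|_{\delta,I}=\|z\|_\infty+\|z\|_{p;I}+\|\rho^z\|_{p/2;I}+\delta\big(\|z'\|_\infty+\|z'\|_{p;I}\big).
$$

The integral $Z=\int z\,dB$ is the limit of the Riemann sums built on $z_sB_{st}+\sum_jz_s^{(j)}\bd_{st}(-r_j)$. The sewing lemma gives, with all variations taken on $[s,t]$,
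\begin{equation}\label{eq:sew}
\Big|Z_{st}-z_sB_{st}-\sum_jz^{(j)}_s\bd_{st}(-r_j)\Big|
\le C\Big(\|\rho^z\|_{p/2}\|B\|_p+\|z'\|_p\sum_j\|\bd(-r_j)\|_{p/2}\Big).
\end{equation}
This is the estimate of \cite{NNT} in variation norms. Jumps of $z$ do not affect its proof, because the right hand side is bounded by the power $3/p>1$ of a superadditive function which tends to $0$ uniformly with $t-s$. Changing $z$ or $z'$ at finitely many points does not change $Z$.

The path $Z$ is controlled, with $Z'=z$. From (\ref{eq:sew}) we get
\begin{equation}\label{eq:int}
\|Z\|_{p;I}+\|\rho^Z\|_{p/2;I}\le C\|z\|_I\Big(\|B\|_{p;I}+\sum_j\|\bd(-r_j)\|_{p/2;I}\Big).
\end{equation}
The product rule gives $|az|_{\delta,I}\le C\|a\|_I|z|_{\delta,I}$. Hence, for integrals starting at the left end of $I$,
\begin{equation}\label{eq:scale}
\Big|\int az\,dB\Big|_{\delta,I}\le C\delta\,\|a\|_I\,|z|_{\delta,I}\qquad\text{if } w(I)\le\delta^p\le1 .
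\end{equation}
The same bound holds with $dt$ in place of $dB$, and with $u\,dt$ if $\int_I|u|\le\delta$.

If $h$ is Lipschitz, the areas of $B+h$ are defined by adding Riemann--Stieltjes integrals, which are $O(|t-s|^{1+\al})$. So $B$ and $B+h$ have the same controlled paths, and $\int z\,d(B+h)=\int z\,dB+\int z\,dh$.

For a controlled path $y$ with $y,y'$ continuous, let $\nu(y;J)$ be the least number of intervals $I$ with $[y]_I\le1$ which partition $J$. We will use three elementary facts.
\begin{enumerate}
\item[(a)] By superadditivity of the variations, $\nu(y;J)\le C(1+[y]_J)^p$.
\item[(b)] Since $\rho^y_{st}=\rho^y_{su}+\rho^y_{ut}+y'_{su}B_{ut}$, the quantity $[y]_J$ is bounded in terms of $\nu(y;J)$ and $\|B\|_{p;J}$.
\item[(c)] By Taylor's formula, $\|f(\fs y)\|_I\le C_f(1+\sum_j[y]_{I-r_j})^2$ if $f\in C_b^\infty$ and $|y'|\le\|\si\|_\infty$.
\end{enumerate}

\section{The delay equation}

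In this section $B$ satisfies Hypothesis \ref{hyp:rp}, and $dB^0_t$ means $dt$. We fix $T\ge4r$ such that $C_0e^{-c_0T}\le\frac14$ and $T\ge T_0+2r$. Here $T_0$ is the constant of Proposition \ref{prop:range}, which depends only on the delays and on the brackets in Hypothesis \ref{hyp:bra}.

A \emph{state} is a path $y\in\cq([-r,0])$ such that $y,y'$ are continuous and $|y'|\le\|\si\|_\infty$. States at other times are defined by translation. A Lipschitz path is a state with $y'=0$. We study
\begin{equation}\label{eq:rde}
dX_t=V_0(\fs X_t)\,dt+\si(\fs X_t)(dB_t+u_t\,dt),\qquad X=y\ \text{ on }[-r,0],
\end{equation}
where $u\in L^1$ and $X'_t=\si(\fs X_t)$ for $t\ge0$. The density $X'$ may jump at $0$, by at most $2\|\si\|_\infty$. This only changes the constants below.

For $t\ge s+r$, let $\Phi_{s,t}(y,u)$ be the state at time $t$ of the solution started from $y$ at time $s$. We set $\Phi=\Phi_{0,T}$.

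\subsection{Linear equations}

\begin{lemma}\label{lem:lin}
Let $a^{ij}$ be matrix-valued delayed controlled paths. Suppose that $[0,T]$ is divided into $\nu$ intervals $I$ with $\|a^{ij}\|_I\le M$ and $w(I)\le\delta^p$, where $\delta$ is small enough in terms of $M$. Then, for controlled paths $y$ and $F$, the equation
$$
Y_t=F_t+\sum_{i=0}^d\sum_{j=0}^k\int_0^ta^{ij}_sY_{s-r_j}\,dB^i_s,\qquad Y=y\ \text{ on }[-r,0),
$$
has a unique solution, and $\|Y\|_{[0,T]}\le C^\nu(\|y\|+\|F\|)$ with $C=C(M,\delta)$. The same holds with $dB+u\,dt$ in place of $dB$ if $\int_I|u|\le\delta$ on each interval.
\end{lemma}

\begin{proof}
Take $\delta<r_1$. On an interval $I=[s,t]$ of the partition, the terms with $j\ge1$ involve only the past. By (\ref{eq:scale}), the term with $j=0$ is a contraction for $|\cdot|_{\delta,I}$. So the solution extends uniquely to $I$, and $\|Y\|_{[-r,t]}\le C(\|Y\|_{[-r,s]}+\|F\|)$. We conclude by iteration.
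\end{proof}

\subsection{A priori bounds}

We need a Lipschitz constant whose logarithm will have exponential moments. As in \cite{CLL}, we obtain it by counting intervals. The roughness of the initial state also enters the count, so we have to show that it is forgotten.

\begin{proposition}\label{prop:apriori}
There are $\delta,c_1>0$ and $C_1\ge1$, independent of $B$, with the following property. Let $N$ be the least number of intervals with $w(I)\le\delta^p$ which partition $[0,T]$, and set
$$S(y)=\|y\|_\infty+c_1\nu(y;[-r,0]).$$
Then (\ref{eq:rde}) has a unique solution. Its norm on $[0,T]$ is bounded in terms of $S(y)$, $\|u\|_{L^1}$ and $w([0,T])$, and
\begin{equation}\label{eq:lyap}
S(\Phi(y,u))\le\tfrac12S(y)+C_1(N+\|u\|_{L^1}).
\end{equation}
If $X,\tilde X$ correspond to $(y,0)$ and $(\tilde y,u)$, and $\Delta:=\|y-\tilde y\|+\|u\|_{L^1}\le1$, then
\begin{equation}\label{eq:lip}
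\|X-\tilde X\|_{[0,T]}\le e^{C_1(S(y)+N)}\Delta .
\end{equation}
\end{proposition}

\begin{proof}
For two controlled paths we have
\begin{equation}\label{eq:diff}
V_i(\fs\tilde X)-V_i(\fs X)=\sum_ja^{ij}(\tilde X-X)_{\cdot-r_j},\qquad
a^{ij}=\int_0^1\partial_jV_i\big(\lambda\fs\tilde X+(1-\lambda)\fs X\big)\,d\lambda .
\end{equation}
On a short interval, consider the paths with the given starting point such that $\|X\|_p+\|\rho^X\|_{p/2}\le1$, $|X'|\le\|\si\|_\infty$ and $\|X'\|_p\le C$. For large $C$ the Picard map preserves this set, by (\ref{eq:int}) and (c). It is a contraction on it by (\ref{eq:diff}) and (\ref{eq:scale}). This gives local existence and uniqueness. The bounds of step (i) hold uniformly on any subinterval $[0,\tau]$ on which the solution exists. They exclude explosion, so we write them for $\tau=T$.

\smallskip\noindent{\it (i)}
Let $\nu_0=\nu(y;[-r,0])$, $M=\sup_{[-r,T]}|X|$ and $N_*=N+\|u\|_{L^1}/\delta$. Let $\nu_1$ be the least number of intervals with $\|X\|_p+\|\rho^X\|_{p/2}\le1$ which partition $[0,T]$. Since $\|X'\|_{p;I}\le C\sum_j\|X\|_{p;I-r_j}$, fact (a) gives
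\begin{equation}\label{eq:nu}
\nu(X;[0,T])\le C(\nu_0+\nu_1),\qquad \nu(X;[T-r,T])\le C\nu_1 .
\end{equation}
Let $b$ be a large integer. In this step, $C$ depends neither on $b$ nor on $\delta$.

Take optimal partitions for $\nu_0$ and $\nu(X;[0,T])$. Keep every $b$-th point, and add the translates of these points by $r_1,\ldots,r_k$. Add further points, so that each interval $I\subset[0,T]$ satisfies
$$w(I)\le\delta^p,\qquad \int_I|u|\le\delta,\qquad \int_I|V_0(\fs X)|\le\tfrac14 .$$
The number of intervals is
$$\nu_*\le C(\nu_0+\nu_1)/b+C(1+M)+N_* .$$
Each $I-r_j$ is covered by at most $b+1$ of the original intervals. By (b) and (c), $\|\si(\fs X)\|_I$ is therefore bounded in terms of $b$. By (\ref{eq:int}) we can choose $\delta=\delta(b)$ so that $Z=\int\si(\fs X)(dB+u\,dt)$ satisfies
$$\|Z\|_{p;I}+\|\rho^Z\|_{p/2;I}\le1/b .$$
It follows that $\nu_1\le\nu_*$ and $\|Z\|_\infty\le\nu_*/b$.

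By Gronwall's lemma, $X$ stays within $C\|Z\|_\infty$ of the solution of (\ref{eq:control}) with zero control. Hence
$$
M\le C(1+\|y\|_\infty+\nu_*/b),\qquad
\sup_{[T-r,T]}|X|\le\tfrac14\|y\|_\infty+C+C\nu_*/b .
$$
For large $b$ the terms $\nu_1/b$ and $\nu_*/b$ can be absorbed, and we get $\nu_*\le C(\|y\|_\infty+\nu_0/b+N_*)$. Thus the final state $\hat y$ satisfies, for some $C_*\ge1$ independent of $b$,
$$
\|\hat y\|_\infty\le\Big(\frac14+\frac{C_*}b\Big)\|y\|_\infty+\frac{C_*}b\nu_0+C_*N_*,\qquad
\nu(\hat y)\le C_*\Big(\|y\|_\infty+\frac{\nu_0}b+N_*\Big).
$$
Choosing $c_1=1/(8C_*)$ and then $b$ large, we obtain (\ref{eq:lyap}). The bound on the norm follows from (\ref{eq:nu}) and (b).

\smallskip\noindent{\it (ii)}
By (a) we have
\begin{equation}\label{eq:Sclose}
S(\tilde y)\le CS(y)\qquad\text{if }\|y-\tilde y\|\le1 .
\end{equation}
So step (i) provides a partition of $[0,T]$ into at most $C(S(y)+N)$ intervals on which $w(I)\le\delta^p$ and all the $[X]_{I-r_j}$, $[\tilde X]_{I-r_j}$ are bounded by a constant independent of $\delta$. The same then holds for the norms $\|a^{ij}\|_I$ in (\ref{eq:diff}). We may assume $\delta$ small enough for Lemma \ref{lem:lin}. Applied to $\tilde X-X$, with $F=\tilde y_0-y_0+\int\si(\fs\tilde X)u\,dt$, that lemma gives (\ref{eq:lip}).
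\end{proof}

It is convenient to combine the two estimates. Set
$$D(y,\tilde y)=\|y-\tilde y\|\,e^{4C_1S(y)},\qquad C_2=C_1+4C_1^2 .$$
If $\|y-\tilde y\|\le1$, then
\begin{equation}\label{eq:D1}
D(\Phi(y,0),\Phi(\tilde y,0))\le e^{C_2N-S(y)}D(y,\tilde y).
\end{equation}
Moreover, for any $A>0$,
\begin{equation}\label{eq:D2}
\|\Phi(y,0)-z\|\le e^{-A}\|y-\tilde y\|\quad\Longrightarrow\quad D(\Phi(y,0),z)\le e^{C_2N-A}D(y,\tilde y).
\end{equation}

\subsection{Regularity of the It\^o map}

\begin{lemma}\label{lem:reg}
Let $t\ge2r$. The map $\Phi_{0,t}$ extends to a $C^1$ map near each $(y,u)$, where $y$ is a state and $u\in L^1$. The map $\Phi_{0,t}(\cdot,0)$ sends bounded sets of states to relatively compact sets, and its derivative at any state is a compact operator. For $u=0$, the paths $X,X'$ are $\al$-H\"older and $\rho^X$ is $2\al$-H\"older on $[r,t]$. Their H\"older norms are bounded in terms of $t$, $S(y)$ and the H\"older norms of $B$ and its areas.
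\end{lemma}

\begin{proof}
Delayed controlled paths form a Banach algebra, and composition with a smooth function is bounded on bounded sets. By Taylor's formula, composition is therefore $C^1$. So (\ref{eq:rde}) is a $C^1$ equation in $(y,u,X)$. Its derivative in $X$ is invertible by Lemma \ref{lem:lin}, and the implicit function theorem gives the first claim.

Let $u=0$, and let $Y$ be either $X$ or a solution of the linearised equation with bounded initial path. Let $z=Y'$ be the integrand of its rough integral. By (\ref{eq:sew}),
$$
|\rho^Y_{ss'}|\le C|s'-s|^{2\al}+C|s'-s|^\al\|\rho^z\|_{p/2;[s,s']} .
$$
Hence $\|Y\|_{p;I}+\|\rho^Y\|_{p/2;I}\le C|I|^\al$ for $I\subset[0,t]$. Now $z$ is a smooth function of $\fs X$ and $\fs Y$. So on $[r,t]$ it is $\al$-H\"older, and $\|\rho^z\|_{p/2;I}\le C|I|^\al$. Using the displayed inequality again, we get $|\rho^Y_{ss'}|\le C|s'-s|^{2\al}$ on $[r,t]$. Since $\al>1/p$, compactness follows from the Arzel\`a--Ascoli theorem and interpolation.
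\end{proof}

The next lemma says that the noise can be imitated by a control, and also cancelled by one.

\begin{lemma}\label{lem:wz}
Assume Hypothesis \ref{hyp:typ}. For any state $y$ and any $u$,
$$
\vp_t(y,u+\dot B^{(\ep)})\to\Phi_{0,t}(y,u),\qquad
\Phi_{0,t}(y,u-\dot B^{(\ep)})\to\vp_t(y,u),
$$
in the sense of uniform convergence of the trajectories on $[0,t]$. In particular, a solution of (\ref{eq:rde}) which starts in an invariant set stays in it.
\end{lemma}

\begin{proof}
The approximations solve (\ref{eq:rde}) for drivers which have the increments of $B$ before time $0$, and those of $B^{(\ep)}$, respectively $B-B^{(\ep)}$, afterwards. By Hypothesis \ref{hyp:typ}(i) and Chen's relation, these drivers and their areas converge in H\"older norm on $[0,t]$. The limits are $(B,\bd)$ and $0$ respectively.

The solutions have bounded norms by Proposition \ref{prop:apriori}, and are equicontinuous by (\ref{eq:int}). Any uniform limit is controlled, by lower semicontinuity of the variations. By (\ref{eq:sew}), the Riemann sums approximate the integrals uniformly in $\ep$. So any limit solves the limiting equation, and we conclude by uniqueness.
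\end{proof}

\section{Action of the brackets on the linearised equation}

In this section $B$ satisfies Hypothesis \ref{hyp:typ}.

\subsection{The range of the derivative}

\begin{proposition}\label{prop:range}
There is $T_0\ge2r$, depending only on the delays and on the brackets in Hypothesis \ref{hyp:bra}, such that for $\tau\ge T_0$ and any state $y$ the range of $\partial_y\Phi_{0,\tau}(y,0)$ is contained in the closure of
$$\big\{\partial_u\Phi_{0,\tau}(y,0)\,u:\ u\in L^1([0,\tau-r])\big\}$$
in $\cq([\tau-r,\tau])$.
\end{proposition}

\begin{proof}
Let $X$ be the solution and $a^{ij}=\partial_jV_i(\fs X)$. For $F\in\cq([0,\tau])$, extended by $0$ to negative times, set
$$(\cj F)_t=\sum_{i,j}\int_0^ta^{ij}_sF_{s-r_j}\,dB^i_s .$$
By Lemma \ref{lem:lin}, ${\rm Id}-\cj$ is invertible. Let $\psi$ be a continuous linear form on $\cq([\tau-r,\tau])$ which vanishes on the set in the statement. By the Hahn--Banach theorem, it is enough to show that $\psi$ vanishes on every solution of the linearised equation. Define a linear form $\Psi$ and row vectors $P_s$ by
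$$
\Psi(F)=\psi\big(({\rm Id}-\cj)^{-1}F\big),\qquad P_sv=\Psi(v\1_{[s,\tau]}),\quad v\in\R^n .
$$
The function $P$ is bounded. If $F$ and $F'$ vanish on $[\tau-r,\tau]$, then $\Psi(F)=\Psi(\cj F)$.

We say that a property holds \emph{in the interior} if it holds on $[c,\tau-c]$, with $c$ depending only on the delays and the brackets. The value of $c$ will increase finitely many times.

\smallskip\noindent{\it (i) Short pulses.}
Let $[s,t]$ be a short interval in the interior. Choose $\delta=C|t-s|^\al$ so that $w\le\delta^p$ on all subintervals of $[0,\tau]$ of this length. A \emph{pulse} is a path $F\1_{[s,t)}$ with $F\in\cq([s,t])$, and its size is $|F|_{\delta,[s,t]}$. Its norm in $\cq([0,\tau])$ is at most $C/\delta$ times its size. We have
$$
\cj(F\1_{[s,t)})=\sum_j\Big(F^j\1_{[s+r_j,t+r_j)}+F^j_{t+r_j}\1_{[t+r_j,\tau]}\Big),\qquad
F^j=\sum_i\int_{s+r_j}^{\cdot}a^{ij}_uF_{u-r_j}\,dB^i_u .
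$$
By (\ref{eq:scale}), the size of $F^j$ is at most $C\delta$ times that of $F$. We apply the identity $\Psi=\Psi\cj$ to four successive generations of pulses. The pulses which remain have norm at most $C\delta^3|F|_{\delta,[s,t]}$. Therefore
\begin{equation}\label{eq:pulse}
\Psi(F\1_{[s,t)})=\sum_{1\le|{\bf j}|\le4}P_{t+r_{\bf j}}F^{\bf j}_{t+r_{\bf j}}+O\big(\delta^3|F|_{\delta,[s,t]}\big).
\end{equation}
Here ${\bf j}$ is a word in $\{0,\ldots,k\}$, $r_{\bf j}$ is the sum of the corresponding delays, and $F^{\bf j}$ has size $O(\delta^{|{\bf j}|}|F|_{\delta,[s,t]})$.

\smallskip\noindent{\it (ii) The adjoint equation.}
Set $A^j_u=\sum_i\int_0^{u+r_j}a^{ij}\,dB^i$. By Lemma \ref{lem:reg}, in the interior this path is controlled in H\"older norms by the shifts of $B$. For constant $F$, formula (\ref{eq:pulse}) reads
\begin{equation}\label{eq:Pexp}
P_s-P_t=\sum_jP_{t+r_j}A^j_{st}+\sum_{j,l}P_{t+r_j+r_l}\int_s^tdA^l_{u+r_j}\,A^j_{su}+O(|t-s|^{3\al}).
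\end{equation}
This shows first that $P$ is $\al$-H\"older in the interior, and then that it is controlled there by the shifts of $B$. These shifts form a geometric rough path, so we may integrate by parts. The two sums in (\ref{eq:Pexp}) become
$$
\sum_j\int_s^t\Big(P_{t+r_j}+\sum_lP_{t+r_j+r_l}A^l_{u+r_j,t+r_j}\Big)\,dA^j_u .
$$
At $u=t$, the integrand has the same value and the same densities as $u\mapsto P_{u+r_j}$. Replacing it by $P_{u+r_j}$ thus changes the integral by $O(|t-s|^{3\al})$. Since $3\al>1$, we conclude that in the interior
\begin{equation}\label{eq:adj}
dP_s=-\sum_{i,j}P_{s+r_j}a^{ij}_{s+r_j}\,dB^i_{s+r_j}.
\end{equation}

\smallskip\noindent{\it (iii) Brackets.}
For $W\in\mathcal W$ with components $W_\rho$, set
$$f_W(s)=\sum_\rho P_{s+\rho}\,W_\rho\big((X_{s+\rho'})_{\rho'\in G}\big).$$
With the convention $[V,W]=DW\,V-DV\,W$, the chain rule and (\ref{eq:adj}) give
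\begin{equation}\label{eq:fW}
df_W=f_{[{\bf V}_0,W]}\,ds+\sum_{i\ge1}\sum_\rho f_{[V_i^\rho,W]}\,dB^i_{s+\rho},
\end{equation}
where only finitely many terms are non-zero.

Suppose that $f_W=0$ in the interior. By Hypothesis \ref{hyp:typ}(ii) and continuity, its densities $f_{[V_i^\rho,W]}$ vanish there. For the same reason, so do the densities of these functions. The rough integrals in (\ref{eq:fW}) are then zero, and hence $f_{[{\bf V}_0,W]}=0$.

To start the induction, let $u$ be continuous and supported in the interior. The choice of $\psi$ gives
$$0=\Psi\Big(\int_0^\cdot\si(\fs X_s)u_s\,ds\Big)=\int P_s\si(\fs X_s)u_s\,ds .$$
The second equality holds because the step approximations of a $C^1$ path converge in $p/2$-variation. Thus $f_{V_i^\rho}=0$ for $i\ge1$. It follows that $f_W=0$ in the interior for the finitely many $W$ of Hypothesis \ref{hyp:bra}, and so $P=0$ in the interior.

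\smallskip\noindent{\it (iv) Conclusion.}
For $\tau\ge T_0$, the interior contains an interval $[s_0,s_0+5r]$. Let $Y$ solve the linearised equation, and set $F=({\rm Id}-\cj)(Y\1_{[s_0,\tau]})$, so that $\psi(Y)=\Psi(F)$. The path $F$ vanishes before $s_0$. From $s_0+r$ on, it is constant with zero density, and this part contributes nothing because $P_{s_0+r}=0$. We cut the rest into $l$ pulses of length $r/l$. By (\ref{eq:pulse}), $\Psi(F)=O(l^{1-3\al})$. Letting $l\to\infty$ gives $\psi(Y)=0$.
\end{proof}

\subsection{Local contraction}

Fix functions $e_1,e_2,\ldots$ in $C_c^\infty((2r,T-r);\R^d)$, of unit $L^1$ norm, whose span is dense in $L^1([2r,T-r])$. For $g\in\R^m$ we write $g\cdot e=\sum g_ie_i$ and $|g|=\sum|g_i|$.

\begin{proposition}\label{prop:contr}
For every $A>0$ there is an integer $m$, depending on $B$, with the following property.

\smallskip\noindent
$(\mathrm C_{A,m})$ For all states with $S(y)\le A$ and $\|y-\tilde y\|\le1/m$, there is $g\in\mathbb Q^m$ with $|g|\le m\|y-\tilde y\|$ such that
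$$
\|\Phi(\tilde y,u+g\cdot e)-\Phi(y,u)\|\le e^{-A}\|y-\tilde y\|
$$
for all $u\in L^1([2r,T-r])$ of norm at most $1/m$.
\end{proposition}

\begin{proof}
We have $\Phi(y,u)=\Phi_{2r,T}(\Phi_{0,2r}(y,0),u)$. The inner map is Lipschitz on bounded sets of states, and it sends $\{S\le A\}$ into a compact set $\ck$ of states.

Fix $z\in\ck$ and $\ep>0$. Let $J_1,J_2$ be the two partial derivatives of $\Phi_{2r,T}$ at $(z,0)$. The image of the unit ball under $J_1$ is totally bounded, by Lemma \ref{lem:reg}. It lies in the closure of $J_2({\rm span}\{e_i\})$, by Proposition \ref{prop:range}. Hence there is $m_z$ such that every $v$ admits $g\in\mathbb Q^{m_z}$ with
$$|g|\le m_z\|v\|,\qquad \|J_1v+J_2(g\cdot e)\|\le\ep\|v\| .$$
The derivative of $\Phi_{2r,T}$ is continuous. So, for the same $g$, the mean value inequality gives
$$\|\Phi_{2r,T}(\hat z+v,u+g\cdot e)-\Phi_{2r,T}(\hat z,u)\|\le2\ep\|v\|$$
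whenever $\hat z-z$, $v$ and $u$ are small enough. We cover $\ck$ by finitely many such neighbourhoods, with $\ep$ chosen small in terms of $A$ and the Lipschitz constant of the inner map.
\end{proof}

\section{Application to the fractional Brownian motion}

From now on $B$ is a fBm indexed by $\R$, and we choose $\al$ so that also $H/2<\al<H$.

\subsection{The delayed L\'evy area}

Smooth approximations of the delayed area are studied in \cite{GR}. We also need the mixed approximations, and we include a proof.

\begin{proposition}\label{prop:fbm}
Almost every path of $B$ satisfies Hypothesis \ref{hyp:typ}, and $\bd(v)$ is the area of \cite{NNT}. The variable $N$ of Proposition \ref{prop:apriori} has exponential moments of all orders.
\end{proposition}

\begin{proof}
{\it 1) Approximation.} For $H>\frac12$ this follows from Young's estimate. Let $H\le\frac12$, set $B^{(0)}=B$, and consider $\int_s^tB^{(\ep_1)}_{s+v,u+v}\otimes dB^{(\ep_2)}_u$, where $\ep_1,\ep_2\in\{0,\ep\}$ are not both zero. Its expectation is the identity matrix times
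$$(t-s)f_\ep'(v)+f_\ep(v-t+s)-f_\ep(v).$$
Here $f_\ep$ is the convolution of $f(x)=\frac12|x|^{2H}$ with the two averaging kernels. For small $\eta>0$, the $(2H-\eta)$-H\"older norm of $f_\ep-f$ is $O(\ep^\eta)$. Moreover $f'_\ep(0)=0$, and $f_\ep'(v)=f'(v)+O(\ep)$ for $v\ne0$.

In the spectral representation of $B$, the centred part is a double Wiener integral. Its kernel is a constant times
$$
\frac{\sin\ep_1\lambda}{\ep_1\lambda}\,\frac{\sin\ep_2\mu}{\ep_2\mu}\,e^{iv\lambda}|\lambda\mu|^{\frac12-H}Q_{st}(\lambda,\mu),\qquad
Q_{st}=\iint_{s<u'<u<t}e^{i(\lambda u'+\mu u)}du'du .
$$
For $|\lambda|\ge|\mu|$, direct integration gives
$$|Q_{01}|\le \frac{C}{1+|\lambda|}\Big(\frac1{1+|\lambda+\mu|}+\frac1{1+|\mu|}\Big),$$
and the symmetric bound holds for $|\mu|\ge|\lambda|$. Since $H>\frac14$, the function $|Q_{01}|^2|\lambda\mu|^{1-2H}(|\lambda|+|\mu|)^{2\eta}$ is integrable for small $\eta$. The product of the two sine factors differs from $1$ by at most $C\ep^\eta(|\lambda|+|\mu|)^\eta$.

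By scaling, the three integrals are thus within $C\ep^\eta|t-s|^{2H-\eta}$ of a common limit in $L^2$. The same holds for all moments, since they belong to the first two chaoses. The Kolmogorov criterion for rough path distances \cite[Theorem 3.3]{FH}, whose proof uses only Chen's relation, and the Borel--Cantelli lemma give Hypothesis \ref{hyp:typ}(i). The first of the three integrals is the Russo--Vallois approximation used in \cite{NNT}.

\smallskip\noindent{\it 2) Roughness.}
Fix a rational $t$ and a finite set $G_0\subset G$. As $h\to0$, the processes $u\mapsto h^{-H}B_{t+\rho,t+\rho+hu}$, $\rho\in G_0$, converge in law to independent fBms, because their cross covariances are $O(h^{2-2H})$. Their values at $u=1,\ldots,d|G_0|$ form a square matrix, whose limit in law is almost surely invertible. So the probability that its least singular value tends to $0$ is zero. Since $2\al>H$, this gives Hypothesis \ref{hyp:typ}(ii).

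\smallskip\noindent{\it 3) Moments.}
We follow \cite{CLL}. A Cameron--Martin path $h$ satisfies $\|h\|_{3/2;[-r,T]}\le C\|h\|_{\mathcal H}$, see \cite{FV}. As $\frac1p+\frac23>1$, the areas of $B+h$ are obtained from those of $B$ by adding Young integrals, and
$$w_{B+h}(I)\le C\Big(w_B(I)+\sum_j\|h\|^p_{3/2;I-r_j}\Big).$$
By superadditivity, $N(B+h)\le C(1+w_B([0,T])+\|h\|_{\mathcal H}^{3/2})$. Borell's inequality now gives $P(N>x)\le Ce^{-cx^{4/3}}$.
\end{proof}

We call $[lT,(l+1)T]$ the \emph{block} $l$. Let $\omega_l$ denote the data of this block, that is, the increments of $B$ on $[lT-r,(l+1)T]$ and the areas $\bd(-r_j)$ on the block. Set $N_l=N(\omega_l)$.

Given $\gamma\in(0,\frac14]$, we define
\begin{equation}\label{eq:const}
\mu=\E N+1,\quad \Lambda=15\mu/\gamma,\quad \Gamma=2C_2\Lambda+2,\quad A=4C_2\Lambda+2\Gamma,\quad M_1=1+4C_1\Lambda .
\end{equation}
The set of data for which $(\mathrm C_{A,m})$ holds increases with $m$. It is defined from Borel conditions by universal quantifiers over Polish spaces and by a countable union. So it is coanalytic, and hence universally measurable. By Proposition \ref{prop:contr}, we can fix $m$ such that this set $\cg$ has probability at least $1-1/A$. The variables
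$$\beta^1_l=N_l+A\1_{\{\omega_l\notin\cg\}}$$
then have mean at most $\mu$.

Let $y_l$ be the state at time $lT$ of a solution of (\ref{eq:main}). Iterating (\ref{eq:lyap}), we get
\begin{equation}\label{eq:iter}
S(y_l)\le2^{-l}S(y_0)+C_1\sum_{j=1}^l2^{1-j}N_{l-j}.
\end{equation}
In particular, $S(y_l)\le M_1$ if $S(y_0)\le2^l$ and $N_{l-j}\le\Lambda j$ for $1\le j\le l$.

\subsection{Averages along the noise}

We use the following inequality \cite[Theorem 1]{CDP}. Let $G_1,\ldots,G_K$ be centred and jointly Gaussian vectors, whose covariance matrix is at most $\chi$ times its block diagonal part. Then, for measurable $f_\ka\ge0$,
\begin{equation}\label{eq:cdp}
\E\prod_\ka f_\ka(G_\ka)\le\prod_\ka\big(\E f_\ka(G_\ka)^\chi\big)^{1/\chi}.
\end{equation}
It extends to Gaussian processes by martingale convergence. Set $\theta'=\min(1,2-2H)$.

\begin{lemma}\label{lem:ld}
Let $Y_0,\ldots,Y_{K-1}\ge0$ satisfy $\E Y_\ka\le\ep$ and $\E e^{\lambda Y_\ka}\le M$. Suppose that they are independent, or that for some $\tau>0$ each $Y_\ka$ is a function of the increments of $B$ on $[(\ka-2)\tau,(\ka+2)\tau]$. Then
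$$P\Big(\sum_\ka Y_\ka\ge2\ep K\Big)\le e^{-cK^{\theta'}},$$
where $c>0$ depends neither on $\tau$ nor on $K$.
\end{lemma}

\begin{proof}
By scaling we may take $\tau=1$. Let $\phi,\phi'$ be step functions supported in the intervals of indices $\ka,\ka'$, with $j=|\ka-\ka'|\ge8$. For each component of $B$, the covariance of their Wiener integrals is
$$H(2H-1)\iint\phi(s)\phi'(t)|t-s|^{2H-2}\,ds\,dt .$$
On a fixed neighbourhood of the two supports, all derivatives of the kernel are $O(j^{2H-2})$. For a test function $\psi$ supported in an interval of fixed length, duality with the Cameron--Martin space gives $|\int\phi\psi|\le C\|\psi\|_{C^1}\|\int\phi\,dB\|_{L^2}$. We cut off the kernel and expand it in a double Fourier series. This shows that the correlation of the two integrals is at most $C|2H-1|j^{2H-2}$.

Summing over $j$, we find that (\ref{eq:cdp}) holds with $\chi=CK^{1-\theta'}$. In the independent case it holds with $\chi=1$. For small $\lambda'>0$ we have $\E e^{\lambda'Y_\ka}\le e^{3\ep\lambda'/2}$. It remains to apply (\ref{eq:cdp}) to the functions $e^{\lambda'Y_\ka/\chi}$ and to use Markov's inequality.
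\end{proof}

For a sequence $(\beta_l)_{l\ge0}$, the \emph{averages of length $j$ at $l$} are the forward average of $\beta_l,\ldots,\beta_{l+j-1}$ and, if $j\le l$, the backward average of $\beta_{l-j},\ldots,\beta_{l-1}$.

\begin{lemma}\label{lem:avg}
Let $\beta_l\ge0$ be i.i.d., or of the form $f(\omega_l)$. Assume that $\beta_0$ has an exponential moment and $\E\beta_0\le\mu$. For every $\ep>0$ there are $L_0,C,c>0$ such that for $L\ge L_0$ and $K\ge1$ the following holds outside an event of probability $Ce^{-cK^{\theta'}}$.
\begin{enumerate}
\item For all but $\gamma K$ integers $\ka\in[K,2K)$, all averages at $\ka L$ are at most $\Lambda$.
\item For all but $\ep K$ integers $\ka\in[K,2K)$, all averages of length $j\ge L/2$ at $\ka L$ are at most $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\ep\le\gamma/2$. Set
$$b_\ka=\Big(\frac1L\sum_{\ka L\le l<(\ka+1)L}\beta_l-2\mu\Big)^+ .$$
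By Jensen's inequality, $b_\ka$ has an exponential moment uniformly in $L$. By the ergodic theorem, $\E b_\ka\le\ep/16$ for large $L$. So Lemma \ref{lem:ld} shows that, outside an event of the stated probability, $\sum_{\ka<K'}b_\ka\le\ep K'/8$ for all $K'\ge4K$.

Consider the intervals $J$ of integers which meet $[K,2K)$ and satisfy $\sum_Jb_\ka>|J|$. They are contained in $[0,4K)$. Their union has a subcover of overlap at most two, so it has at most $\ep K$ points. Let $\ka$ lie outside this union. An average of length $j\ge L/2$ at $\ka L$ is covered by an interval $J\ni\ka$ of at most $5j/L$ groups of $L$ indices. It is therefore at most $5(2\mu+1)\le\Lambda$. This proves (2).

By the maximal ergodic theorem, the probability that some average of length $j<L/2$ at $\ka L$ exceeds $\Lambda$ is at most $2\mu/\Lambda\le\gamma/4$. Lemma \ref{lem:ld}, applied to the indicators of these events, gives (1).
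\end{proof}

\subsection{The control system}

We say that a trajectory runs \emph{freely} when $u=0$. Every free trajectory enters the ball of radius $M_0=2C_0$. Running freely for a time $r$ maps bounded sets of $\cac$ to relatively compact sets. Let $\ck_0$ be the closure of the image of that ball under this map.

Two paths are \emph{$\ep$-merged at time $t$} if they can be steered, each with its own control, to segments at time $t$ of norm less than $M_0$ and at distance less than $\ep$. They are \emph{mergeable} if for every $\ep>0$ this holds for some $t$.

\begin{lemma}\label{lem:near}
For every $M$ there is $\ep_0(M)>0$ with the following property. For every $\ep>0$ there is $t_0$ such that any two paths of norm at most $M$, at distance at most $\ep_0(M)$, are $\ep$-merged at every time $t\ge t_0$.
\end{lemma}

\begin{proof}
We use the constants (\ref{eq:const}) with $\gamma=\frac14$. After running freely for a time $r$, the two paths are close in Lipschitz norm. They define states with $S\le C(M)$ and $D\le C(M)\ep_0\le1/m$.

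Let $j$ be large. By the maximal ergodic theorem, we can pick a path of $B$ satisfying Hypothesis \ref{hyp:typ} for which the forward averages of $\beta^1$ at $0$ and the backward averages of $N$ at $j$ are at most $\Lambda$. We drive both states by this path. On each block where $\omega_l\in\cg$ and the first state has $S\le A$, we add to the second equation the control given by $(\mathrm C_{A,m})$.

By (\ref{eq:D1}) and (\ref{eq:D2}), block $l$ multiplies $D$ by at most $e^{C_2\beta^1_l-A}$. So $D$ stays below $1/m$, and it is at most $e^{-j}$ at time $jT$. By (\ref{eq:iter}), the first state then has norm $\|\cdot\|_\infty$ at most $M_1$. By Lemma \ref{lem:wz}, we can replace the noise by controls, with an additional error $e^{-j}$. Finally we let both paths run freely for any time in $[t',t'+T]$, where $t'$ is a large constant. Their norms are then less than $M_0$, and their distance is at most $Ce^{-j}$.
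\end{proof}

In particular, two paths are mergeable as soon as they are $\ep_0(M_0)$-merged at some time. Since $\vp_t(\cdot,u)$ is continuous, the set of mergeable pairs is open. Let $\mathcal O(\xi)$ be the closure of the set of all $\vp_t(\xi,u)$. It is an invariant set.

\begin{proposition}\label{prop:control}
Every invariant set contains a minimal set, and there are finitely many minimal sets. If $\mathcal O(\xi)\cap\mathcal O(\tilde\xi)\ne\emptyset$, then $\xi$ and $\tilde\xi$ are mergeable.
\end{proposition}

\begin{proof}
{\it (i)} Every invariant set meets the compact set $\ck_0$, so Zorn's lemma gives the first claim. Suppose that two minimal sets contain sufficiently close points of $\ck_0$. By Lemma \ref{lem:near}, their intersections with $\ck_0$ are then at distance zero. So the two sets meet, and they coincide. Compactness of $\ck_0$ gives the second claim.

\smallskip\noindent{\it (ii)}
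We show that $\xi$ and $\vp_\tau(\xi,u)$ are mergeable for all $\xi$, $u$ and $\tau$. This is clear for $\tau=0$. Assume it for some $\tau$, and let $0\le\tau'\le\tau_0$, where $\tau_0$ is a small constant. Set $\xi_1=\vp_{\tau'}(\xi,u)$ and $\xi_2=\vp_{\tau+\tau'}(\xi,u)$.

By assumption, we can steer $\xi_1,\xi_2$ in some time $t$ to segments $\xi_1',\xi_2'$ of norm less than $M_0$ and at distance less than $\tau_0$. Let $\xi$ first move to $\xi_1$ and then copy the control of $\xi_1$. With zero control afterwards, the trajectories from $\xi$ and $\xi_2$ are, at time $t+r+\tau'$, at
$$\vp_r(\xi_1',0)\qquad\text{and}\qquad\vp_{r+\tau'}(\xi_2',0).$$
These segments have norm at most $C$ and distance at most $C\tau_0$, where $C$ depends only on the equation. For small $\tau_0$ they are mergeable by Lemma \ref{lem:near}. So the claim holds for $\tau+\tau'$, and hence for all $\tau$.

\smallskip\noindent{\it (iii)}
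If $\mathcal O(\xi)$ and $\mathcal O(\tilde\xi)$ meet, they have a common point of norm less than $M_0$. We steer both paths close to this point. Say that $\tilde\xi$ arrives earlier, by a time $\tau\ge0$. From there we apply Lemma \ref{lem:near} and then run freely for a time $r$. For every $\ep>0$ we obtain $t$ and $z,\tilde z\in\ck_0$ at distance less than $\ep$, such that $\xi$ reaches $z$ at time $t$ and $\tilde\xi$ reaches $\tilde z$ at time $t-\tau$. The lag $\tau$ does not depend on $\ep$.

So the pair can be steered to $(z,\vp_\tau(\tilde z,0))$. This point is within $\ep$ of the compact set $\{(x,\vp_\tau(x,0)):x\in\ck_0\}$, which consists of mergeable pairs by (ii). Since mergeability is an open condition, the proof is complete.
\end{proof}

This proves part (1) of Theorem \ref{thm:main}.

\subsection{Steering in the presence of noise}

From now on $(F^0,\ldots,F^{q'})$ denotes either $(\cac,F_1,\ldots,F_q)$ or a pair $(F_i,F_i)$. We use the constants (\ref{eq:const}) with $\gamma=1/(2q'+10)$.

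Let $\xi^i\in F^i$ for $0\le i\le q'$. By Proposition \ref{prop:control}, $\xi^0$ is mergeable with some $\xi^i$, $i\ge1$. Bounded tuples enter a compact set after running freely for a time $r$. So they can be $\ep_0(M_0)$-merged within a bounded time, and Lemma \ref{lem:near} gives the following uniform statement.

\smallskip\noindent
$(*)$ \emph{For all $M$ and $\ep>0$, and all $t$ large enough, every such tuple with norms at most $M$ has an index $i\ge1$ for which $\xi^0$ and $\xi^i$ are $\ep$-merged at time $t$.}

\begin{proposition}\label{prop:steer}
For every $\delta_0>0$ there are integers $l_0,m'$ and functions $f_1,\ldots,f_{m'}\in C_c^\infty((2r,l_0T-r);\R^d)$ such that $B$ has the following property with probability at least $1-\gamma/2$.

\smallskip\noindent
$(\mathrm S)$ For all states $y^i\in F^i$ with $S(y^i)\le M_1$, there are $i\ge1$ and $j,j'\le m'$ such that
$$D\big(\Phi_{0,l_0T}(y^0,f_j+u),\ \Phi_{0,l_0T}(y^i,f_{j'}+u')\big)\le\delta_0$$
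for all $u,u'\in L^1([2r,l_0T-r])$ of norm at most $1/m'$.
\end{proposition}

\begin{proof}
Choose $w_0$ with $P(w([0,T])>w_0)\le\gamma/8$, and let $\ep_1>0$ be small. If $w([0,T])\le w_0$, the tuples of states at time $2r$ lie in a compact set $\ck$ depending on $B$. Their paths belong to the sets $F^i$ and are bounded by a deterministic constant. By $(*)$, we can choose $l_0$ such that any such tuple contains a pair, with indices $0$ and $i$, which is $\ep_1$-merged at time $t_1-T$, where $t_1=(l_0-1)T$.

Fix a path $B$ satisfying Hypothesis \ref{hyp:typ}, with $w([0,T])\le w_0$ and $w([t_1,t_1+T])\le w_0$. Fix a tuple in $\ck$, and let $u^0,u^i$ be the merging controls, extended by zero. We use the controls
$$u^0-\dot B^{(\ep)}\1_{[2r,t_1]}\qquad\text{and}\qquad u^i-\dot B^{(\ep)}\1_{[2r,t_1]} .$$
This amounts to using $u^0,u^i$ with the driver $\bar B=B-\int\dot B^{(\ep)}\1_{[2r,t_1]}$.

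On $[2r,t_1]$, the increments and areas of $\bar B$ tend to zero. By Proposition \ref{prop:apriori} and (\ref{eq:int}), the integrals $Z=\int\si(\fs X)\,d\bar B$ of the two solutions satisfy $\|Z\|_p+\|\rho^Z\|_{p/2}\to0$ there. By Lemma \ref{lem:wz}, the solutions converge uniformly to the two deterministic trajectories. On $[t_1-T-r,t_1]$, these trajectories are bounded by $C$ and are within $C\ep_1$ of each other, where $C$ depends only on the equation and $T$.

On $[t_1-T,t_1]$ we have $dX=V_0(\fs X)\,dt+dZ$ and $X'=\si(\fs X)$. Hence, for small $\ep$, the two states at time $t_1$ have norm at most $C$ and distance at most $C\ep_1$, as paths controlled by $\bar B$.

On the last block, Hypothesis \ref{hyp:typ}(i) and Chen's relation give $w_{\bar B}\le Cw_0$ for small $\ep$. By (\ref{eq:D1}), the states at time $l_0T$ satisfy $D\le C(w_0)\ep_1$. By continuity of $\Phi_{2r,l_0T}$ and (\ref{eq:Sclose}), a bound $C'(w_0)\ep_1$ holds in a neighbourhood of the tuple and of the two controls. We take $\ep_1$ with $C'(w_0)\ep_1\le\delta_0$.

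Let $(f_j)$ be a sequence in $C_c^\infty((2r,l_0T-r);\R^d)$ which is dense in $L^1$. By compactness of $\ck$, property $(\mathrm S)$ holds for some $m'$ depending on $B$. This is true on an event of probability at least $1-\gamma/4$. Property $(\mathrm S)$ is monotone in $m'$, and it is measurable for the same reason as $(\mathrm C_{A,m})$. So a large deterministic $m'$ has the required probability.
\end{proof}

\section{Stationary solutions}

\subsection{The coupling}

A random state is \emph{admissible} if it is a measurable function of $(B_s)_{s\le0}$ and of a uniform variable $U$ independent of $B$. By conditional independence, the state at time $0$ of a stationary solution can be represented in this form.

\begin{proposition}\label{prop:coupling}
There are $C,c>0$ with the following property. Let $y^i\in F^i$, $0\le i\le q'$, be admissible states, and let $t\ge0$. Then there are copies of the pairs $(y^i,B)$ on one probability space, with noises $B^{[i]}$ and solutions $X^{[i]}$, such that outside an event of probability
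$$Ce^{-ct^\theta}+\sum_iP\big(S(y^i)>e^{ct}\big)$$
there is $i\ge1$ with
$$|X^{[0]}_s-X^{[i]}_s|+\sup_{u\ge s}\big|B^{[0]}_{su}-B^{[i]}_{su}\big|\le Ce^{-cs}\qquad\text{for all }s\ge t .$$
\end{proposition}

The strategy is as follows. We make $K$ attempts, one every $L$ blocks. Each attempt starts with a window of $l_0$ blocks, in which independent perturbations may bring two solutions close. After the window we use the local contraction, with perturbations of decreasing amplitude. For $H<\frac12$, the covariance of $B$ leaves room for about $t^{2H}$ such attempts. For $H>\frac12$ there is room for about $t$ attempts, and the rate is the one of Lemma \ref{lem:avg}.

\begin{proof}
{\it 1) Decomposition of the noise.}
We may assume that $t$ is large. Set
$$K=\lfloor c't^{\min(2H,1)}\rfloor,\qquad L=\lfloor t/(4KT)\rfloor .$$
For small $c'$, we have $L^{2H}\ge K^{1-2H}$, and $L$ exceeds any given constant. Also, $K^{\theta'}$ is of order $t^\theta$.

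For $\ka\in[K,2K)$, the \emph{window} $\ka$ consists of the blocks $\ka L,\ldots,s_\ka-1$, where $s_\ka=\ka L+l_0$. We will have $L\ge2l_0$. A block $l\ge KL$ outside the windows is \emph{active}. For an active block we set $a_l=a(1+l-s_\ka)^{-2}$, where $s_\ka$ is the largest of these times with $s_\ka\le l$. For other blocks we set $a_l=0$.

Let $\eta_l\in\R^m$ and $\zeta_\ka,\tilde\zeta_\ka\in\R^{m'}$ be independent standard Gaussian vectors. We claim that for small $a,a'>0$ there is an independent Gaussian process $R$ such that
\begin{equation}\label{eq:dec}
B^{[0]}_s=R_s+\int_0^s\Big(\sum_la_l\,\eta_l\cdot e(u-lT)+\sum_\ka a'\,\zeta_\ka\cdot f(u-\ka LT)\Big)du
\end{equation}
is a fBm. It is enough that each of the two sums defines an operator of norm at most $\frac12$ from $\ell^2$ to the Cameron--Martin space. Indeed, the difference of the two covariances is then non-negative definite.

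The Cameron--Martin product of the primitives of two test functions is $c_H\int|\lambda|^{2H-1}\hat\phi\,\overline{\hat\psi}\,d\lambda$. When one function is translated by $jT$, this is $O(h(j))$. Here $h(j)=(1+|j|)^{-2H}$ for $H\ne\frac12$, and $h(j)=(1+|j|)^{-2}$ for $H=\frac12$. Our choice of $L$ gives
$$\sup_j\sum_{K\le\ka<2K}h(j-\ka L)\le C .$$
This bounds the second operator by a constant times $a'$. For the first one we use
$$
\sum_{l,l'}a_la_{l'}|x_l||x_{l'}|h(l-l')\le\sum_l|x_l|^2\sum_{l'}a_{l'}^2h(l-l')\le Ca^2\sum_l|x_l|^2 .
$$
The claim follows. The bound on $a$ depends only on $m$, and the bound on $a'$ only on $f_1,\ldots,f_{m'}$.

A standard Gaussian variable is the product of a uniform variable on $[-1,1]$ and an independent $\chi_3$ variable, and the inverse of the latter has mean less than $1$. So we may assume that, given i.i.d. vectors $\varrho_l$, each $\eta_l$ is uniform on the box $\prod_j[-\varrho_l^j,\varrho_l^j]$. Let $d_l$ be the distance from $\eta_l$ to the boundary of its box. Then $P(md_l\le x)\le x$. Choose $M_2$ with $P(|\varrho_l|>M_2)\le1/A$, and set
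$$\beta^2_l=\log^+\frac1{md_l}+A\1_{\{|\varrho_l|>M_2\}} .$$
These variables are i.i.d., have an exponential moment, and have mean at most $2\le\mu$.

We now fix the constants, in this order. First we take $a\le1/(2mM_2)$, small enough for (\ref{eq:dec}) and at most $1$. Then we set $\delta_0=ae^{-2\Lambda}/m^2$. Then we take $l_0,m'$ and the $f_j$ from Proposition \ref{prop:steer}, and finally $a'$. None of them depends on $K$ or $L$.

\smallskip\noindent{\it 2) The other noises.}
For $i\ge1$, we define $B^{[i]}$ by (\ref{eq:dec}), with the same $R$ and with vectors $\eta^i_l,\zeta^i_\ka$ which we construct in chronological order. All the noises equal $R$ on $(-\infty,0]$, so the initial states are functions of $(R,U)$.

Let $y^i_l$ be the state of $X^{[i]}$ at time $lT$, and $D^i_l=D(y^0_l,y^i_l)$. At the ends of the windows and of the active blocks, all noises have the increments of $R$ on $[lT-r,lT]$. So the states there belong to the same Banach space. The quantities $\omega_l,N_l,\beta^1_l$ refer to $B^{[0]}$.

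In window $\ka$ we set
$$\zeta^i_\ka=\zeta_\ka\ \text{ if } D^i_{\ka L}\le\delta_1:=\delta_0e^{-C_2\Lambda L},\qquad \zeta^i_\ka=\tilde\zeta_\ka\ \text{ otherwise.}$$
On an active block $l$, let $\Phi^R$ be the solution map driven by $R$. Let $g^i_l$ be the first $g\in\mathbb Q^m$, in a fixed enumeration, such that $|g|\le m\|y^0_l-y^i_l\|$ and
$$
\big\|\Phi^R(y^i_l,(a_lx+g)\cdot e)-\Phi^R(y^0_l,a_lx\cdot e)\big\|\le e^{-A}\|y^0_l-y^i_l\|
\quad\text{for all $x$ in the box.}
$$
If there is no such $g$, let $g^i_l=0$. We define $\eta^i_l$ as $\eta_l+g^i_l/a_l$, with each coordinate reduced modulo the side of the box.

The vector $g^i_l$ depends only on $(R,U,\varrho)$ and on the earlier vectors. A translation of a torus preserves the uniform law. Hence, given $(R,U,\varrho)$, the family $(\eta^i,\zeta^i)$ has the law of $(\eta,\zeta)$. So each $B^{[i]}$ is a fBm independent of $U$.

\smallskip\noindent{\it 3) A sufficient condition.}
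Suppose that for some $i\ge1$ and some $s=s_\ka$,
\begin{equation}\label{eq:suff}
D^i_s\le\delta_0,\quad\text{and all forward averages of $\beta^1$ and $\beta^2$ at $s$ are at most }\Lambda .
\end{equation}
We show by induction that
\begin{equation}\label{eq:decay}
D^i_{s+j}\le\delta_0e^{-\Gamma j}\qquad\text{for all }j\ge0 .
\end{equation}
Assume this up to $j$, and let $l=s+j$.

Suppose that block $l$ is active. Then
$$|g^i_l|/a_l\le m\delta_0e^{-\Gamma j}(1+j)^2/a<e^{-\Lambda(j+1)}/m\le d_l .$$
So no reduction takes place, and $a_l\eta^i_l=a_l\eta_l+g^i_l$. If the search for $g$ succeeds, (\ref{eq:D2}) applies. Otherwise (\ref{eq:D1}) applies. The search does succeed if $\omega_l\in\cg$, $|\varrho_l|\le M_2$ and $S(y^0_l)\le A$. This follows from $(\mathrm C_{A,m})$, because $a_l|x-\eta_l|\le1/m$ on the box. In all cases,
$$D^i_{l+1}\le e^{C_2(\beta^1_l+\beta^2_l)-A}D^i_l .$$

Suppose that block $l$ lies in a window $\ka'$. This window starts at least $L/2$ blocks after $s$, so $D^i_{\ka'L}\le\delta_0e^{-\Gamma L/2}\le\delta_1$. The two noises therefore have the same increments in the window, and $D^i_{l+1}\le e^{C_2N_l}D^i_l$.

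At least half of the blocks $s,\ldots,l$ are active, and $2C_2\Lambda-A/2=-\Gamma$. This proves (\ref{eq:decay}).

By (\ref{eq:lip}), on the block $l=s+j$ we then have
$$|X^{[0]}-X^{[i]}|\le(1+m)e^{C_1N_l}D^i_l\le Ce^{-j}.$$
The variation of $B^{[0]}-B^{[i]}$ on this block is at most $mD^i_l$. Since $s\le2KL$ and $t\ge4KLT$, the conclusion of the proposition follows from (\ref{eq:suff}).

\smallskip\noindent{\it 4) Probability of (\ref{eq:suff}).}
Let $E_\ka$ be the event that the forward averages of $\beta^1$ and $\beta^2$ at $s_\ka$, of length at most $L/2$, are at most $\Lambda$. These averages involve only active blocks, so $E_\ka$ does not depend on the vectors $\zeta$. Let $I_\ka$ be the indicator of
$$E_\ka\cap\big\{\exists i\ge1:\ D^i_{\ka L}\le\delta_1\ \text{ or }\ D^i_{s_\ka}\le\delta_0\big\}.$$
Let $\mathcal F_\ka$ be generated by $R,U,\varrho$, all the $\eta_l$, and the $\zeta_{\ka'},\tilde\zeta_{\ka'}$ with $\ka'<\ka$. The event $E_\ka$ and the states $y^i_{\ka L}$ are $\mathcal F_\ka$-measurable. Set $\pi_\ka=\E(I_\ka|\mathcal F_\ka)$.

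Choose $M_3$ with $P(|\zeta_\ka|>M_3)\le\gamma/2$. We call $\ka$ \emph{favourable} if
\begin{itemize}
\item $E_\ka$ holds and $|\zeta_\ka|\le M_3$;
\item $S(y^i_{\ka L})\le M_1$ for $0\le i\le q'$;
\item the noise $B^{[0]}$, shifted by $\ka LT$, has property $(\mathrm S)$.
\end{itemize}
We claim that $\pi_\ka\ge\pi_*$ for favourable $\ka$, where $\pi_*>0$ depends neither on $K$ nor on $L$. If some $D^i_{\ka L}\le\delta_1$, then $\pi_\ka=1$. Otherwise, consider the set of values of $(\zeta_\ka,\tilde\zeta_\ka)$ which lead to $I_\ka=1$. It is determined by $\mathcal F_\ka$, and $\pi_\ka$ is its Gaussian measure. By $(\mathrm S)$, it contains a product of two balls of radius $1/(a'm')$, whose centres have norm at most $M_3+1/a'$. This proves the claim.

We apply Lemma \ref{lem:avg}, with $\ep=\pi_*/32$, to $(\beta^1_{l+l_0})_l$, to $(\beta^2_{l+l_0})_l$, and to the sequences $N$ of the $q'+1$ noises. This fixes the lower bound on $L$. We apply Lemma \ref{lem:ld} to the failure of $(\mathrm S)$ and to the events $|\zeta_\ka|>M_3$. We discard the exceptional events, of total probability at most $Ce^{-cK^{\theta'}}$, and also the events $S(y^i)>2^{KL}$. By (\ref{eq:iter}), at most $(q'+5)\gamma K=K/2$ indices are then unfavourable. So $\sum\pi_\ka\ge\pi_*K/2$.

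Since $\E(e^{-I_\ka}|\mathcal F_\ka)\le e^{-\pi_\ka/2}$, we have $\E\exp\sum(\pi_\ka/2-I_\ka)\le1$. Hence $\sum I_\ka\ge\pi_*K/8$, outside a further event of probability $e^{-\pi_*K/8}$.

This number exceeds $3\ep K$. So some $\ka$ with $I_\ka=1$ is not exceptional in Lemma \ref{lem:avg}(2) for any of the three sequences $(\beta^1_{l+l_0})$, $(\beta^2_{l+l_0})$ and $(N_l)$. For this $\ka$, all forward averages in (\ref{eq:suff}) are at most $\Lambda$. The sum of the $N_l$ over the window is at most $\Lambda L$. So, by (\ref{eq:D1}), $D^i_{\ka L}\le\delta_1$ also implies $D^i_{s_\ka}\le\delta_0$. Thus (\ref{eq:suff}) holds. As $KL\ge t/(8T)$, the proof is complete.
\end{proof}

\subsection{Proof of parts (2) and (3) of Theorem \ref{thm:main}}

\noindent{\it 1) Existence.}
Start the equation from a Lipschitz path in $F_i$. The solution stays in $F_i$ by Lemma \ref{lem:wz}, and $\E S(y_l)$ is bounded by (\ref{eq:iter}). We shift $(X,B,\bd)$ by an independent time which is uniform on $[0,t]$, and let $t\to\infty$. By Lemma \ref{lem:reg} and (\ref{eq:sew}), on each compact interval the shifted processes satisfy
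\begin{multline*}
\Big|X_{ss'}-V_0(\fs X_s)(s'-s)-\si(\fs X_s)B_{ss'}\\
-\sum_j\partial_j\si(\fs X_s)\,\si(\fs X_{s-r_j})\,\bd_{ss'}(-r_j)\Big|\le M|s'-s|^{3\al},
\end{multline*}
where $M$ and $\sup|X|$ are bounded in probability. So their laws are tight for locally uniform convergence.

Any limit is stationary and has its segments in $F_i$. The law of $(B,\bd)$ is fixed and the inequality above passes to the limit, so the limit solves (\ref{eq:main}). The conditional independence says that
$$\E\big[f(X_{\le0},B_{\le0})\big(g(B)-\E(g(B)|B_{\le0})\big)\big]=0$$
for bounded continuous $f,g$. This also passes to the limit. Indeed, the law of $B$ is fixed, so the second factor can be approximated in $L^1$ by continuous functions, uniformly along the sequence.

\smallskip\noindent{\it 2) Uniqueness in $F_i$.}
We apply Proposition \ref{prop:coupling}, with the pair $(F_i,F_i)$, to two stationary solutions with segments in $F_i$. Letting $t\to\infty$ and using stationarity, we see that they have the same law. We call this solution $X^{[i]}$.

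\smallskip\noindent{\it 3) Ergodicity and decomposition.}
Let $(X,B)$ be a stationary solution, and let $E$ be a shift-invariant event of positive probability. The increments of fBm are ergodic, so $P(E|B)$ is constant. Moreover, $E$ coincides almost surely with an event of $(X_s,B_s)_{s\le0}$. Hence the law conditioned on $E$ is again a stationary solution. By step 2, each $X^{[i]}$ is therefore ergodic.

For a general stationary solution, we apply Proposition \ref{prop:coupling} with $(\cac,F_1,\ldots,F_q)$. The distance from the segment at time $t$ to $\bigcup F_i$ tends to zero in probability. By stationarity, it is zero. The $F_i$ are disjoint and invariant, so the events that the segments belong to $F_i$ are shift-invariant. Conditioning on them shows that the solution is a mixture of the $X^{[i]}$.

\smallskip\noindent{\it 4) Support.}
Let $\Sigma\subset F_i$ be the support of $X^{[i]}$, and let $y$ be its state at time $0$. For $f\in C_c^\infty((0,\infty);\R^d)$, adding $\int f$ to the noise does not change $y$. By the Cameron--Martin theorem, the segment at time $t$ of the solution with control $f$ therefore belongs to $\Sigma$ almost surely. By density and continuity, this holds almost surely for all controls in $L^1$ at once. Lemma \ref{lem:wz} then gives $\vp_t(y,u)\in\Sigma$. So $\Sigma$ is invariant, and $\Sigma=F_i$. This proves part (2).

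\smallskip\noindent{\it 5) Rate.}
For a stationary solution, (\ref{eq:iter}) started in the remote past gives $S(y_0)\le C_1\sum_{j\ge1}2^{1-j}N_{-j}$, which is integrable. For $\xi\in C^1$ we have $S(\xi)\le C(1+\|\xi\|_{C^1})$. Part (3) now follows from Proposition \ref{prop:coupling} and Markov's inequality. \qed

\subsection{Examples and optimality}\label{sec:ex}

By Proposition \ref{prop:control}, $q=1$ if and only if some path belongs to all the sets $\mathcal O(\xi)$.

\smallskip\noindent{\it 1) Elliptic noise.}
If $\si$ has rank $n$ everywhere, the fields $V_1^0,\ldots,V_d^0$ satisfy Hypothesis \ref{hyp:bra}. Any smooth continuation of $\xi$ solves (\ref{eq:control}) for a suitable control. So $q=1$.

\smallskip\noindent{\it 2) A delayed feedback loop.}
Let $d=1$ and consider
\begin{align*}
dX^1_t&=\big(b(\fs X_t)-\lambda_1X^1_t\big)\,dt+\si_1(\fs X_t)\,dB_t,\\
dX^i_t&=\big(g_i(X^{i-1}_{t-\tau_i})-\lambda_iX^i_t\big)\,dt,\qquad 2\le i\le n .
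\end{align*}
Here $\lambda_i>0$, the $\tau_i$ are among the delays, the functions $b,\si_1,g_i$ belong to $C_b^\infty$, and $\si_1$ and the $g_i'$ never vanish. Hypothesis \ref{hyp:diss} is clear.

The finite combinations of elements of $\mathcal W$, with coefficients depending smoothly on finitely many variables, are stable under brackets with ${\bf V}_0$. They include all the $\partial/\partial x^1_\rho$. Modulo the directions of index at most $i$, we have
$$[\partial/\partial x^i_\rho,{\bf V}_0]=g_{i+1}'(x^i_\rho)\,\partial/\partial x^{i+1}_{\rho+\tau_{i+1}} .$$
Hypothesis \ref{hyp:bra} follows by induction on $i$. If we steer $x^1$ to $0$ and keep it there, the other coordinates converge to limits which do not depend on $\xi$. So $q=1$.

\smallskip\noindent{\it 3) Proof of part (4) of Theorem \ref{thm:main}.}
We take $n=2$ and $d=4$, with coefficients depending only on the present. Let $(\varrho,\phi)$ be polar coordinates, and let $\mathcal A$ be the annulus $1\le\varrho\le2$. We choose smooth fields as follows.
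\begin{itemize}
\item $V_0=b(\varrho)\partial_\varrho$, where $b>0$ on $(0,\frac32)$, $b<0$ on $(\frac32,\infty)$, $b(\varrho)=\varrho$ near $0$, and $b(\varrho)=-\varrho$ near infinity.
\item $V_1$ has compact support and equals $\partial_\phi$ on $\mathcal A$.
\item $V_2$ has compact support and equals $(\varrho-1)(2-\varrho)\partial_\varrho$ on $\mathcal A$.
\item $V_3,V_4$ are the two Cartesian coordinate fields, multiplied by a $C_b^\infty$ function which vanishes exactly on $\mathcal A$.
\end{itemize}
Hypothesis \ref{hyp:diss} holds. The fields $V_1,\ldots,V_4$ and $[V_0,V_2]$ span $\R^2$ everywhere. The constant path with $\varrho=\frac32$ and $\phi=0$ can be approached from every initial path, so $q=1$.

The control system preserves $\mathcal A$, and $\dot\phi=u^1$ there. By Lemma \ref{lem:wz}, a solution starting in $\mathcal A$ has angle $\phi_t=\phi_0+B^1_t$. Hence
$$\E\cos\phi_t=e^{-t^{2H}/2}\cos\phi_0 .$$
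Suppose that part (3) held with an exponent $\theta_1>2H$. Comparing the initial angles $0$ and $\pi$, we would get $2e^{-t^{2H}/2}\le C(e^{-ct}+e^{-ct^{\theta_1}})$ for all $t$. This is impossible for $H<\frac12$. \qed

\end{document}
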